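# Nonmetric scaling under noise. Inconsistency of Kruskal's stress and an efficient correction

Claude

*Autonomous unpublished manuscript*

**Abstract.** The paper considers the question of whether Kruskal's nonmetric multidimensional scaling recovers a configuration from noisy dissimilarities as the number $n$ of objects grows. The answer is negative. In the plane, the method is inconsistent for every smooth noise mechanism and every density bounded above and below on a convex body. In any dimension $d\ge2$, under Gaussian errors, it is inconsistent for every bounded compactly supported density and all noise levels outside a discrete set. The failure concerns all local minimizers of the stress. It is not caused by the passage from numbers to ranks. If the stress is normalized by the geometric mean of the spacings of the disparities, then in the Gaussian model its minimizer obeys finite sample Fisher and Wilks expansions. Its risk is $nd+o(n)$ in units of the noise variance. No estimator does better in the local minimax sense, even if the monotone link and the noise level are known.

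## 1. Introduction

Nonmetric multidimensional scaling places $n$ objects in $\mathbb R^d$ using only the order of their dissimilarities. It goes back to Shepard (1962) and Kruskal (1964) and is a standard tool in psychometrics and ecology. Let $\delta_e$ be the dissimilarities, where $e=\{i,j\}$ runs over the $N=n(n-1)/2$ pairs. For a configuration $y=(y_1,\dots,y_n)\in\mathbb R^{nd}$, let $D(y)\in\mathbb R^N$ be the vector of distances $|y_i-y_j|$. Write $(k)$ for the pair with the $k$th smallest dissimilarity and define
$$
\Delta_kg=g_{(k+1)}-g_{(k)},\qquad 
\mathcal C=\{g\in\mathbb R^N:\ \Delta_kg\ge0,\ k=1,\dots,N-1\}.
$$
Elements of $\mathcal C$ are called *disparities*. Kruskal's method minimizes the *stress*
$$
S(y)=\min_{g\in\mathcal C}\frac{\|g-D(y)\|}{\|D(y)\|}.\tag{1.1}
$$

Suppose that the dissimilarities are noisy measurements of the distances in a true configuration $x$. The basic model is
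$$
\delta_e=G\bigl(D_e(x)+\sigma\varepsilon_e\bigr),\tag{1.2}
$$
with independent standard normal errors $\varepsilon_e$, an unknown strictly increasing link $G$ and an unknown $\sigma>0$. Each point enters $n-1$ observations. Does the minimizer of the stress therefore approach $x$, up to a similarity, as $n\to\infty$? To our knowledge this question has remained open.

The existing theory concerns neighboring problems. Without noise, the ranking determines the configuration in the limit; see Shepard (1966), Kleindessner and von Luxburg (2014), Arias-Castro (2017) and Arias-Castro, Berenfeld and Kane (2023). Brady (1985), the closest statistical study, treats consistency when repeated judgments are summarized by means, medians or rank statistics. Jain, Jamieson and Nowak (2016) obtain error bounds from noisy triplet comparisons, and Damrich and Kobak (2026) study robustness to high-dimensional noise in the coordinates. For *metric* data, Li et al. (2020) and Vishwanath and Arias-Castro (2025) establish root-$n$ accuracy of classical scaling, and the latter paper shows that this rate is minimax.

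Our results are of two kinds. First, Kruskal's method is inconsistent: under broad conditions, a fixed neighborhood of the truth eventually contains no local minimizer of $S$. The fitted disparities estimate the regression of distance on dissimilarity and are shrunk toward the mean distance. Close points therefore repel each other with a force that does not vanish as $n$ grows.

Second, in the model (1.2) the defect can be removed by changing the denominator in (1.1). Consider
$$
S^\circ(y)=\inf_{g\in\operatorname{int}\mathcal C}\ \frac{\|g-D(y)\|}{\bigl(\prod_k\Delta_kg\bigr)^{1/(N-1)}} .
$$
It is convenient to work with the quasi-log-likelihood
$$
L(m)=\max_{g\in\operatorname{int}\mathcal C}\Bigl\{-\tfrac12\|g-m\|^2+\sum_{k=1}^{N-1}\log\Delta_kg\Bigr\},\qquad m\in\mathbb R^N,\tag{1.3}
$$
and the estimator
$$
\tilde\theta\in\operatorname*{argmax}_{\theta\in\mathbb R^{nd}}L(D(\theta)).\tag{1.4}
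$$
Maximizing over a common scale factor gives $\sup_{t>0}L(tD(y))=\mathrm{const}-(N-1)\log S^\circ(y)$. Thus $\tilde\theta$ is a suitably scaled minimizer of $S^\circ$. It uses only the ranking, has no tuning parameter, and estimates $\theta^*=x/\sigma$. We show that, with high probability,
$$
\|D(\tilde\theta)-D(\theta^*)-P\varepsilon\|^2\le Cn^{9/10}\sqrt{\log n},
$$
where $P$ projects onto the tangent space of the model and $\|P\varepsilon\|^2\approx nd$. The leading term is that of linearized least squares applied to the unobserved metric data. A matching lower bound shows that ranks and metric data have the same local minimax risk to first order, including the constant.

The logarithmic term in (1.3) is a discrete Jacobian. Jacobian terms for parametric transformations are due to Box and Cox (1964), and Ramsay (1977) developed likelihood-based scaling with such transformations. Logarithms of spacings appear in Cheng and Amin (1983) and Ranneby (1984). For rank likelihoods in regression of fixed dimension, see Pettitt (1982), Bickel and Ritov (1997) and Hoff and Basu (2026). Here the parameter dimension is of order $\sqrt N$ and the model is nonlinear and nonsmooth. We handle this with the bracketing technique of Spokoiny (2012), in which the criterion is enclosed between two quadratic processes and the Fisher and Wilks expansions follow by comparing them.

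The paper is arranged as follows. Section 2 lists the conditions. Section 3 proves the inconsistency of Kruskal's method. Section 4 establishes the bracketing bound and the local expansions for (1.3). Section 5 adds concentration and the minimax bound. Section 6 checks the conditions for a randomly sampled configuration.

## 2. Conditions

The dimension $d$ is fixed. We write $|\cdot|$ for the Euclidean norm in $\mathbb R^d$ and $\|\cdot\|$ for the Euclidean norm in $\mathbb R^N$ or $\mathbb R^{nd}$. The vector of ones is $\mathbf 1$, and $\bar h$ is the mean of the entries of $h$. Since $\sum_{i<j}|v_i-v_j|^2\le n\|v\|^2$,
$$
\|D(y)-D(y')\|\le\sqrt n\,\|y-y'\|.\tag{2.1}
$$

### 2.1. Conditions on the sampling scheme

The negative result uses two conditions.

**(X)** *The points $x_1,x_2,\dots$ are i.i.d. from a law $\mu$ on $\mathbb R^d$, $d\ge2$, with a bounded density $f$ and compact support of diameter $R$.*

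**(Q)** *Given the points, the $\delta_e$ are independent with Lebesgue densities $q(\cdot\mid D_e(x))$. The map $r\mapsto q(\cdot\mid r)$ is twice continuously differentiable from $[0,R]$ to $L^1(\mathbb R)$.*

Condition (Q) covers (1.2), because applying $G^{-1}$ does not change the ranking. It also covers $\delta_e=G(D_e(x))+\varepsilon_e$ when $G\in C^2$ and the error density has two integrable derivatives.

### 2.2. Conditions on the configuration

The positive results concern the model (1.2) with a deterministic $\theta^*=x/\sigma$. Put $\eta=n^{-1/5}$. Let $\rho(\theta,\theta^\circ)$ be the minimum of $\|T\theta-\theta^\circ\|$ over isometries $T$ of $\mathbb R^d$. The conditions involve one constant $A\ge1$.

**(B)** *All distances satisfy $D_e(\theta^*)\le A$.*

**(S)** *For every $i$,*
$$
\sum_{j\ne i}\min\bigl\{1,\ \eta^2/|\theta_i^*-\theta_j^*|^2\bigr\}\le An\eta .
$$

**(I)** *For every $\theta^\circ$ with $\max_i|\theta^\circ_i-\theta^*_i|\le\eta$, every $\theta\in\mathbb R^{nd}$ and every $c\in\mathbb R$,*
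$$
n\,\rho^2(\theta,\theta^\circ)\le A\,\|D(\theta)-D(\theta^\circ)-c\mathbf 1\|^2 .
$$

Condition (S) excludes very tight clusters. Condition (I) expresses identifiability; the constant $c$ appears because a common shift does not affect ranks. Section 6 shows that all three conditions follow from (X) with high probability.

### 2.3. Probabilistic tools

We use three standard inequalities; see Chapters 3 and 5 of Wainwright (2019).

**(T1)** Let $Z$ be a Gaussian vector with identity covariance, possibly conditioned on a convex set with nonempty interior. If $F$ is 1-Lipschitz, then $\mathbb P(|F(Z)-\mathbb EF(Z)|>t)\le2e^{-t^2/4}$.

**(T2)** Let $\Phi$ be a $\Lambda$-Lipschitz map from a subset of a ball of radius $r$ in $\mathbb R^k$ into $\mathbb R^N$. If $\gamma$ is centered Gaussian with covariance at most $I$, then $\mathbb E\sup_v\langle\gamma,\Phi(v)\rangle\le\Lambda r\sqrt k$. This follows from the Sudakov–Fernique inequality.

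**(T3)** Let $Y=\sup_a\sum_eF_{a,e}(Z_e)$ with independent $Z_e$. Suppose that $F_{a,e}$ takes values in an interval of length $c_{a,e}$ and that $\sum_ec_{a,e}^2\le c^2$ for all $a$. Then $\mathbb P(Y\ge\mathbb EY+t)\le e^{-t^2/(4c^2)}$.

## 3. Inconsistency of Kruskal's method

The stress is invariant under similarities. We therefore use the loss
$$
\ell(y,x)=\inf_T\frac1n\sum_{i=1}^n|Ty_i-x_i|^2,
$$
where $T$ runs over all similarities of $\mathbb R^d$. Call the method *strongly inconsistent* if there is a constant $c>0$ such that, almost surely for all large $n$, every local minimizer $y$ of $S$ satisfies $\ell(y,x)\ge c$.

**Theorem 3.1.** *Assume (X).*

*(a) Let $d=2$. Suppose that the support of $\mu$ is convex and that $f$ is bounded away from zero on it. Then Kruskal's method is strongly inconsistent for every noise mechanism satisfying (Q).*

*(b) Let $d\ge2$ be arbitrary and let the data follow (1.2). There is a set $\Sigma_\mu\subset(0,\infty)$, with only finitely many points in each interval $[\sigma_0,\infty)$, $\sigma_0>0$, such that Kruskal's method is strongly inconsistent for every $\sigma\notin\Sigma_\mu$ and every link $G$.*

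**Remark 3.1.** The conclusion covers all local minimizers, so a better starting point does not help. We do not know whether $\Sigma_\mu$ is always empty. By (a), it is empty in the planar case described there.

The proof derives a balance equation that consistency would require and then shows that this equation fails.

### 3.1. The balance equation

Write $D_{12}=|x_1-x_2|$. Let $\alpha$ minimize $\mathbb E\{D_{12}-\alpha(\delta_{12})\}^2$ over nondecreasing functions. By truncation we may take $0\le\alpha\le R$. Define
$$
\bar\alpha(r)=\int\alpha(t)\,q(t\mid r)\,dt,\qquad 
\lambda=\frac{\mathbb E\alpha^2(\delta_{12})}{\mathbb ED_{12}^2},\qquad 
k(r)=\bar\alpha(r)-\lambda r .
$$
By (Q), $k\in C^2[0,R]$. Extend it to a $C^2$ function on $[0,\infty)$ and put
$$
V(z)=\int k(|z-z'|)\,\frac{z-z'}{|z-z'|}\,\mu(dz').\tag{3.1}
$$
This is the mean force on a point at $z$. The balance equation is $V=0$, $\mu$-almost everywhere.

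**Proposition 3.2.** *Assume (X) and (Q). If $\int|V|^2d\mu>0$, then Kruskal's method is strongly inconsistent.*

*Proof.* Averages over pairs of any fixed bounded function of $(x_i,x_j,\delta_{ij})$, symmetric in $i,j$, converge almost surely to their expectation. This follows from Hoeffding's inequalities for independent sums and for $U$-statistics, together with the Borel–Cantelli lemma. Nondecreasing functions with values in $[0,R]$ have finite $L^1$ bracketing numbers. Hence $N^{-1}\sum_e\{D_e(x)-a(\delta_e)\}^2$ converges uniformly over such functions $a$.

Let $\Pi$ be the projection onto $\mathcal C$ and let $\alpha(\delta)=(\alpha(\delta_e))_e\in\mathcal C$. The vector $\Pi D(x)$ has the form $a(\delta)$ with $a$ as above. The projection inequality, uniform convergence and optimality of $\alpha$ give
$$
\|\Pi D(x)-\alpha(\delta)\|^2\le\|D(x)-\alpha(\delta)\|^2-\|D(x)-\Pi D(x)\|^2\le o(N).
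$$

Suppose that $y$ is a local minimizer with $\ell(y,x)<c$. After a similarity, $\|y-x\|^2\le cn$. By (2.1), $\|D(y)-D(x)\|^2\le4cN$. Thus $g=\Pi D(y)$ satisfies
$$
N^{-1/2}\|g-\alpha(\delta)\|\le2\sqrt c+o(1).\tag{3.2}
$$
In particular, $g\neq0$ for small $c$ and large $n$.

We have $S^2(y)=1-\|g\|^2/\|D(y)\|^2$. Also, $\|\Pi m\|\ge\langle g,m\rangle/\|g\|$ for all $m$, with equality at $m=D(y)$. Therefore, for any direction $v$, the function
$$
t\mapsto\langle g,D(y+tv)\rangle/\|D(y+tv)\|
$$
has a local maximum at zero. Take $v_i=V(x_i)$ and compute the right derivative:
$$
\frac1N\sum_{i<j}\{g_{ij}-\lambda_yD_{ij}(y)\}\,\langle u_{ij}(y),v_i-v_j\rangle\le0,
\qquad\lambda_y=\frac{\|g\|^2}{\|D(y)\|^2}.\tag{3.3}
$$
Here $u_{ij}(y)$ is the unit vector along $y_i-y_j$, or along $v_i-v_j$ if $y_i=y_j$.

With $b=y-x$,
$$
|u_{ij}(y)-u_{ij}(x)|\le2\min\{1,\ |b_i-b_j|/D_{ij}(x)\}.
$$
The mean square of the left side over pairs is therefore at most $4\,\mathbb P(D_{12}\le c^{1/4})+16\sqrt c+o(1)$. Combine this with (3.2) and the boundedness of $V$ on the support of $\mu$. The left side of (3.3) then differs from
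$$
\mathbb E\bigl[\{\alpha(\delta_{12})-\lambda D_{12}\}\langle u_{12}(x),V(x_1)-V(x_2)\rangle\bigr]=2\int|V|^2d\mu
$$
by at most $\beta(c)+o(1)$, uniformly in $y$, where $\beta$ is deterministic and $\beta(c)\to0$ as $c\to0$. For small $c$ this contradicts (3.3). ∎

The next lemma isolates the repulsion at short distances. Put
$$
U(z)=\int\frac{\mu(dz')}{|z-z'|}.
$$

**Lemma 3.3.** *Assume (X) and (Q). Then $k(0)>0$, the function $U$ is continuous, $V$ is continuously differentiable, and*
$$
\operatorname{div}V(z)=(d-1)k(0)\,U(z)+\int k_1(|z-z'|)\,\mu(dz'),\tag{3.4}
$$
*where $k_1(r)=(d-1)\{k(r)-k(0)\}/r+k'(r)$ is locally Lipschitz on $[0,\infty)$.*

*Proof.* For a Lipschitz function $\psi$ and small $t$, both $\alpha\pm t\psi(\alpha)$ are nondecreasing. Hence
$$
\mathbb E\bigl[\{D_{12}-\alpha(\delta_{12})\}\,\psi(\alpha(\delta_{12}))\bigr]=0.\tag{3.5}
$$
Take $\psi(a)=(1-a/s)_+$ and let $s\to0$. Since $D_{12}>0$ almost surely, we obtain $\mathbb P(\alpha(\delta_{12})=0)=0$. Zero belongs to the support of $D_{12}$, so the continuity in (Q) gives $\int_{\{\alpha=0\}}q(t\mid0)\,dt=0$. Thus $k(0)=\bar\alpha(0)>0$.

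The kernel $k(|z|)z/|z|$ has a weak gradient of order $1/|z|$ near the origin, which is locally integrable for $d\ge2$. Its divergence equals $(d-1)k(0)/|z|+k_1(|z|)$. Convolving with the bounded compactly supported density $f$ proves the remaining assertions. ∎

### 3.2. Proof of Theorem 3.1(a)

Let $\Omega$ be the support of $\mu$ and suppose that the balance equation holds. Then $V=0$ on $\Omega$, and Lemma 3.3 implies that $U$ is Lipschitz on $\Omega$. We show that this is impossible.

Choose a disc in $\Omega$ that touches the boundary. Take coordinates in which the contact point is the origin and the center is $(a,0)$, $a>0$. By convexity, $\Omega\subset\{z_1\ge0\}$. For $p_t=(t,0)$ with $0<t<a/2$,
$$
U(p_t)-U(0)=\int\frac{2tz_1-t^2}{|z|\,|z-p_t|\,(|z|+|z-p_t|)}\,f(z)\,dz .
$$
The fraction is negative only when $z_1<t/2$. There $|z-p_t|\ge|z|$, and its absolute value is at most $\min\{1/|z|,\ t^2/(2|z|^3)\}$. The negative contribution is thus at most $3\pi t\sup f$ in absolute value.

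The sector $\{z_1\ge|z|/2,\ 2t\le|z|\le a\}$ lies in the disc, and on it the fraction is at least $t/(4|z|^2)$. Consequently,
$$
U(p_t)-U(0)\ge\frac\pi6\Bigl(\inf_\Omega f\Bigr)\,t\log\frac a{2t}-3\pi t\sup f .
$$
This contradicts the Lipschitz property as $t\to0$. Proposition 3.2 completes the proof. ∎

### 3.3. Proof of Theorem 3.1(b)

We may take $G$ to be the identity. Put $b=\sigma^{-2}$ and indicate the dependence on $b$ by a subscript. We show that $\Psi(b)=\int|V_b|^2d\mu$ is real analytic on $(0,\infty)$ and has a positive limit at zero. It then has finitely many zeros in each interval $(0,b_0]$, and Proposition 3.2 gives the result.

*Analyticity.* We have $\mathbb E(D_{12}\mid\delta_{12}=z)=M_b(bz)$, where
$$
M_b(t)=\frac{\mathbb E\,D_{12}\exp(tD_{12}-bD_{12}^2/2)}{\mathbb E\exp(tD_{12}-bD_{12}^2/2)} .
$$
The derivative of $M_b$ is a variance. So this conditional expectation is increasing and equals $\alpha_b(z)$, and
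$$
\bar\alpha_b(r)=\int M_b(t)\,(2\pi b)^{-1/2}\exp\{-(t-br)^2/(2b)\}\,dt .
$$
Let $t$ be real and let $b$ be complex with $\operatorname{Re}b>0$ and $|\operatorname{Im}b|<R^{-2}$. The exponentials in $M_b(t)$ have arguments in $[-1/2,1/2]$. Hence $M_b(t)$ is holomorphic in $b$ and $|M_b(t)|\le R/\cos(1/2)$. It follows that $\bar\alpha_b(r)$ is holomorphic and locally bounded in $b$, uniformly in $r\in[0,R]$.

By (3.5) with $\psi(a)=a$, we have $\lambda_b=\mathbb E\{D_{12}\bar\alpha_b(D_{12})\}/\mathbb ED_{12}^2$. The coordinates of $V_b(z)$ are therefore holomorphic and locally bounded in $b$, uniformly over the support of $\mu$. Thus $\Psi$ is real analytic.

*The limit $b\to0$.* By bounded convergence, $\bar\alpha_b(r)\to\mathbb ED_{12}$. Hence $\Psi(b)\to\int|V_0|^2d\mu$, where $V_0$ is given by (3.1) with
$$
k(r)=\mathbb ED_{12}-\lambda_0r,\qquad\lambda_0=(\mathbb ED_{12})^2/\mathbb ED_{12}^2 .
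$$
This is the force field of scaling with equal dissimilarities, a problem studied by Buja et al. (1994).

Suppose that $V_0=0$ almost everywhere on $E=\{f>0\}$. The gradient of a Sobolev function vanishes almost everywhere on each of its level sets. Therefore $\operatorname{div}V_0=(d-1)(\mathbb ED_{12})U-d\lambda_0$ vanishes almost everywhere on $E$, and $U$ is almost everywhere constant there.

Let $U_s$ be the convolution of $f$ with $(|z|^2+s^2)^{-1/2}$. Then $U\in W^{1,2}_{\rm loc}$ and $\nabla U_s\to\nabla U$ in $L^2_{\rm loc}$ as $s\to0$. For $d\ge3$ this holds because the gradients of the kernels converge in $L^1_{\rm loc}$. For $d=2$ it follows from Plancherel's identity, since the kernel has Fourier transform $2\pi e^{-s|\omega|}/|\omega|$.

Consequently, $\nabla U=0$ almost everywhere on $E$, and $\int\langle z,\nabla U_s(z)\rangle\,\mu(dz)\to0$. On the other hand, symmetrization gives
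$$
\int\langle z,\nabla U_s(z)\rangle\,\mu(dz)=-\frac12\,\mathbb E\frac{D_{12}^2}{(D_{12}^2+s^2)^{3/2}}\ \longrightarrow\ -\frac12\,\mathbb ED_{12}^{-1}<0 .
$$
This contradiction shows that $\Psi(0+)>0$. ∎

## 4. Local inference for the corrected criterion

In this section and the next, assume (1.2), (B), (S) and (I). Put
$$
m^*=D(\theta^*),\qquad Z=m^*+\varepsilon .
$$
The observed ranking is the ranking of $Z$. The function $L$ is finite and concave, being a partial maximum of a jointly concave function, and the maximizer in (1.3) is unique.

Fix a radius $r\ge2\sqrt{Ad}$. Constants $C$ depend only on $A,d,r$ and may change from line to line. We assume $n\ge C$. "With high probability" means with probability at least $1-Cn^{-3}$.

### 4.1. Quadratic bracketing

The local set consists of increments of the distance map and their contractions toward zero:
$$
\mathcal H(r)=\{D(s\theta^*+v)-sD(\theta^*):\ 0\le s\le1,\ \|v\|\le r\}.
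$$
Its elements satisfy $|h_{ij}|\le|v_i-v_j|$ and $\|h\|\le r\sqrt n$.

Let $\varphi$ be the standard normal density and define
$$
\bar\varphi(t)=\frac1N\sum_e\varphi(t-m_e^*),\qquad 
K_{ee'}=\int\frac{\varphi(t-m_e^*)\,\varphi(t-m_{e'}^*)}{N\bar\varphi(t)}\,dt .
$$
The matrix $K$ describes the curvature lost by not knowing the link.

**Theorem 4.1.** *With high probability, for all $h\in\mathcal H(r)$,*
$$
\langle\varepsilon,h\rangle-\tfrac12\|h\|^2-Cn^{4/5}\ \le\ L(m^*+h)-L(m^*)\ \le\ \langle\varepsilon,h\rangle-\tfrac12\langle h,(I-K)h\rangle+Cn^{4/5}.\tag{4.1}
$$
*Moreover, with $\kappa=e^{-A^2/4}/\sqrt2$,*
$$
0\preceq K\preceq I,\qquad\operatorname{tr}K\le e^{A^2},\qquad\langle h,(I-K)h\rangle\ge\kappa\|h-\bar h\mathbf 1\|^2\quad(h\in\mathbb R^N).\tag{4.2}
$$

The two quadratic forms differ by a matrix of bounded trace, while the model has about $nd$ dimensions. This is why the link costs nothing to first order.

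Let $u_{ij}$ be the unit vector along $\theta_i^*-\theta_j^*$, chosen arbitrarily if the points coincide. Define $J:\mathbb R^{nd}\to\mathbb R^N$ by $(Jv)_{ij}=\langle u_{ij},v_i-v_j\rangle$, and let $J^+$ be its pseudoinverse. Put
$$
P=JJ^+,\qquad\xi=P\varepsilon,\qquad\omega_n=n^{9/10}\sqrt{\log n}.
$$

**Corollary 4.2.** *With high probability, every maximizer $\tilde\theta$ of $L(D(\theta))$ over the set $\{\rho(\theta,\theta^*)\le r\}$ satisfies*
$$
\|D(\tilde\theta)-m^*-\xi\|^2\le C\omega_n,\qquad n\,\rho^2(\tilde\theta,\theta^*+J^+\varepsilon)\le C\omega_n,\tag{4.3}
$$
$$
\bigl|\,2\{L(D(\tilde\theta))-L(m^*)\}-\|\xi\|^2\bigr|\le C\omega_n .\tag{4.4}
$$

The proofs occupy the rest of this section.

### 4.2. Recovery of the latent values

Let $g^*$ be the maximizer in (1.3) at $m=m^*$. Put $\zeta=g^*-m^*$ and $\gamma_k=\Delta_kg^*$. Let $a_k\in\mathbb R^N$ be the indicator of the ranks above $k$, centered to have mean zero. Then
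$$
z=\bar z\mathbf 1+\sum_k(\Delta_kz)\,a_k\quad(z\in\mathbb R^N),\qquad\|a_k\|^2\le\min(k,N-k).
$$
The first order conditions for $g^*$ are
$$
\langle\zeta,\mathbf 1\rangle=0,\qquad\langle\zeta,a_k\rangle=1/\gamma_k .\tag{4.5}
$$
In contrast to Kruskal's disparities, $g^*$ reproduces the latent vector $Z$ itself.

**Lemma 4.3.** *For each $q\ge1$, $(\mathbb E\|g^*-Z\|^{2q})^{1/q}\le C_{q,A}\log N$. In particular, $\|\zeta-\varepsilon\|\le n^{1/4}$ with high probability.*

*Proof.* Condition on the ranking, which fixes $g^*$, and write $\mathbb E'$ for the conditional expectation. By (4.5), the variables $\bar Z$ and $Y_k=\Delta_kZ$ have joint density proportional to
$$
\exp\Bigl\{-\tfrac12\|z-g^*\|^2-\sum_ky_k/\gamma_k\Bigr\},\qquad z=\bar z\mathbf 1+\sum_ky_ka_k,
$$
on $\mathbb R\times[0,\infty)^{N-1}$. In particular, $\sqrt N(\bar Z-\bar g^*)$ is standard normal. Hence
$$
\mathbb E'\|Z-g^*\|^2=1+\sum_kc_k,\qquad c_k=\mathbb E'\bigl[(Y_k-\gamma_k)\langle a_k,Z-g^*\rangle\bigr].
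$$

Fix $k$ and write the marginal density of $Y_k$ as $e^{-F}$. Differentiation under the integral gives
$$
F'(y)=1/\gamma_k+\mathbb E'\bigl[\langle a_k,Z-g^*\rangle\mid Y_k=y\bigr],
$$
and $F''(y)$ equals $\|a_k\|^2$ minus a conditional variance. Let $p_0=e^{-F(0)}$ and $\nu=\mathbb E'Y_k$. Integration by parts yields $\mathbb E'F'(Y_k)=p_0$ and $\mathbb E'[Y_kF'(Y_k)]=1$. Therefore
$$
c_k=2-\gamma_kp_0-\nu/\gamma_k\le2-2\sqrt{p_0\nu}\le2(1-p_0\nu)_+ .
$$
Now $1-p_0\nu$ is the conditional covariance of $Y_k$ and $F'(Y_k)$. Since $F''\le\|a_k\|^2$, it is at most $\|a_k\|^2\,\mathbb E'Y_k^2$. We conclude that
$$
\mathbb E'\|Z-g^*\|^2\le1+2\sum_k\min(k,N-k)\,\mathbb E'Y_k^2 .\tag{4.6}
$$

Next we bound the unconditional moments of the spacings. Let $k\ge N/2$. Given $Z_{(k)}=t$ and the set of pairs of larger rank, the corresponding $N-k$ values are independent Gaussians conditioned to exceed $t$. Their means lie in $[0,A]$. If $t\ge-1$, their hazard rates on $[t,\infty)$ are thus at least some $c_A>0$, and $Y_k$ is stochastically dominated by an exponential variable of rate $c_A(N-k)$.

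The event $Z_{(k)}<-1$ has probability at most $e^{-cN}$ by Hoeffding's inequality, and always $Y_k\le A+2\max_e|\varepsilon_e|$. The case $k<N/2$ is symmetric. Hence
$$
(\mathbb EY_k^{2q})^{1/q}\le C_{q,A}/\min(k,N-k)^2 .
$$

By the inequalities of Jensen and Minkowski, the right side of (4.6) has $L^q$ norm at most $C_{q,A}\log N$. By (T1) for the conditional law,
$$
\mathbb E'\|Z-g^*\|^{2q}\le C_q\bigl(1+\mathbb E'\|Z-g^*\|^2\bigr)^q .
$$
This proves the moment bound. The last assertion follows from $\zeta-\varepsilon=g^*-Z$ and Markov's inequality with $q=7$. ∎

### 4.3. Proof of Theorem 4.1

Let $t_n=\sqrt{(2/5)\log n}$ and $W=[-t_n,A+t_n]$. On this window,
$$
\bar\varphi(t)\ge\varphi(A+t_n)\ge n^{-3/10}.\tag{4.7}
$$

**Lemma 4.4.** *There is a constant $C_0=C_0(A,d)$, independent of $r$, such that the following bounds hold with high probability for all $h\in\mathcal H(r)$ and $t\in W$:*
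$$
|\langle\varepsilon,h\rangle|\le C_0rn,\tag{4.8}
$$
$$
\Bigl|\sum_eh_e\bigl\{1(Z_e>t)-\mathbb P(Z_e>t)\bigr\}\Bigr|\le Cn,\tag{4.9}
$$
$$
\Bigl|\sum_e\bigl\{1(Z_e>t)-\mathbb P(Z_e>t)\bigr\}\Bigr|+\Bigl|\sum_e\varepsilon_e1(Z_e>t)-N\bar\varphi(t)\Bigr|\le Cn\sqrt{\log n}.\tag{4.10}
$$
*On the same event, each object belongs to at most $4n^{4/5}$ pairs with $Z_e\notin W$.*

*Proof.* Let $\varepsilon'$ be a standard Gaussian vector. Fix a set $E$ of pairs and a value of $s$. By (2.1) and (T2), the supremum over $\|v\|\le r$ of $\pm\sum_{e\in E}\varepsilon'_eh_e$ has mean at most $rn\sqrt d$. It is $r\sqrt n$-Lipschitz in $\varepsilon'$. Moving $s$ to a grid of mesh $1/n$ changes $h$ by at most $2A$ in norm. Hence (T1) and a union bound give, for any family $\mathcal E$ of at most $N+1$ sets,
$$
\mathbb E\max_{E\in\mathcal E}\ \sup_{h\in\mathcal H(r)}\Bigl|\sum_{e\in E}\varepsilon'_eh_e\Bigr|\le C(A,d)\,rn .
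$$
Taking $E$ to be the set of all pairs and using (T1) proves (4.8). For (4.9), symmetrize with Gaussian multipliers and condition on $Z$. There are at most $N+1$ sets of the form $\{e:Z_e>t\}$, so the last display bounds the expected supremum. Then apply (T3) with $c^2=r^2n$.

For (4.10), split $\varepsilon_e$ into its positive and negative parts. Each resulting sum is monotone in $t$, has independent sub-Gaussian terms, and has an $N$-Lipschitz expectation. A union bound on a grid of mesh $1/n$ suffices, because $\mathbb E\,\varepsilon_e1(Z_e>t)=\varphi(t-m_e^*)$. Finally, $\mathbb P(Z_e\notin W)\le2n^{-1/5}$, and the last assertion follows from the Chernoff bound. ∎

*Proof of (4.2).* The matrix $K$ is positive semidefinite and doubly stochastic, so $0\preceq K\preceq I$. Jensen's inequality for $1/\bar\varphi$ gives $K_{ee}\le e^{A^2}/N$. The bound $\bar\varphi\le(2\pi)^{-1/2}$ gives $K_{ee'}\ge\kappa/N$. Thus
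$$
\langle h,(I-K)h\rangle=\tfrac12\sum_{e,e'}K_{ee'}(h_e-h_{e'})^2\ge\kappa\|h-\bar h\mathbf 1\|^2 .
$$

*Proof of (4.1).* Work on the events of Lemmas 4.3 and 4.4. Substitute $g=g^*+u$ in (1.3), and put $\tau_k=\Delta_ku/\gamma_k$ and $\chi(\tau)=\tau-\log(1+\tau)$. By (4.5), $\langle\zeta,u\rangle=\sum_k\tau_k$. This gives the identity
$$
L(m^*+h)-L(m^*)=\langle\zeta,h\rangle-\tfrac12\|h\|^2+\mathcal R(h),
$$
$$
\mathcal R(h)=\max_u\Bigl\{\langle h,u\rangle-\tfrac12\|u\|^2-\sum_k\chi(\tau_k)\Bigr\}.
$$
The choice $u=0$ shows that $\mathcal R(h)\ge0$. Also, $|\langle\zeta-\varepsilon,h\rangle|\le rn^{3/4}$. It remains to prove
$$
\mathcal R(h)\le\tfrac12\langle h,Kh\rangle+Cn^{4/5}.\tag{4.11}
$$

Let $u$ attain the maximum. Since $\mathcal R(h)\ge0$ and $\chi\ge0$, we have $\|u\|\le2\|h\|$ and $\sum_k\chi(\tau_k)\le\|h\|^2/2$. The inequality $\chi(\tau)\ge\tau^2/(2+2|\tau|)$ implies $|\tau|\le\sqrt{2\chi(\tau)}+2\chi(\tau)$. Hence
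$$
\sum_k|\tau_k|\le\sqrt N\|h\|+\|h\|^2\le Cn^{3/2}.
$$
If $k<N$ and $Z_{(k)}\in W$, then (4.5), (4.7), (4.10) and Lemma 4.3 yield
$$
\frac1{\gamma_k}=\sum_{j>k}\zeta_{(j)}\ge Nn^{-3/10}-Cn\sqrt{\log n}-\sqrt N\,n^{1/4}\ge\tfrac12Nn^{-3/10}.
$$
Therefore the sum of $|\Delta_ku|=\gamma_k|\tau_k|$ over these $k$ is at most $Cn^{-1/5}$. At least $N/2$ of the $Z_e$ lie in $W$, so $|u_e|\le Cn^{-1/2}$ for one of them. It follows that $|u_e|\le Cn^{-1/5}$ for all of them.

Let $k_1,\dots,k_2$ be the ranks of the values in $W$ and define
$$
\psi(z)=u_{(k_1)}1(z>-t_n)+\sum_{k=k_1}^{k_2-1}\Delta_ku\ 1(z>Z_{(k)})-u_{(k_2)}1(z>A+t_n).
$$
Almost surely, $\psi(Z_e)=u_e$ if $Z_e\in W$, and $\psi(Z_e)=0$ otherwise. Both $\psi$ and $\psi^2$ are linear combinations of indicators $1(z>t)$ with $t\in W$. The absolute values of their coefficients sum to at most $Cn^{-1/5}$ and $Cn^{-2/5}$, respectively. Since (4.9) and (4.10) are uniform in $t$,
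$$
\begin{aligned}
\sum_{e:Z_e\in W}\bigl(h_eu_e-\tfrac12u_e^2\bigr)
&\le\int\Bigl\{\psi(z)\sum_eh_e\varphi(z-m_e^*)-\tfrac12\psi^2(z)N\bar\varphi(z)\Bigr\}dz+Cn^{4/5}\\
&\le\tfrac12\langle h,Kh\rangle+Cn^{4/5}.
\end{aligned}
$$
The last step maximizes the integrand over the value $\psi(z)$. The remaining pairs contribute at most
$$
\tfrac12\sum_{e:Z_e\notin W}h_e^2\le\sum_{\{i,j\}:Z_{ij}\notin W}\bigl(|v_i|^2+|v_j|^2\bigr)\le4r^2n^{4/5}.
$$
This proves (4.11) and the theorem. ∎

### 4.4. Linearization of the distances

Define the remainder $Q(v)=D(\theta^*+v)-m^*-Jv$, and let $p$ be the rank of $J$.

**Lemma 4.5.** *(a) If $\max_i|v_i|\le\eta$ and $\max_i|v_i'|\le\eta$, then*
$$
\|Q(v)-Q(v')\|^2\le32An\eta\,\|v-v'\|^2 .
$$

*(b) It holds that $nd-d(d+1)/2\le p\le nd$ and $\|J^+\|_{\rm op}^2\le2A/n$.*

*(c) With high probability, $\sup_{\|v\|\le r}|\langle\varepsilon-\xi,\ D(\theta^*+v)-m^*\rangle|\le C\omega_n$.*

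*Proof.* (a) The entry $Q_{ij}(v)$ is a 2-Lipschitz function of $v_i-v_j$. On the ball $|v_i-v_j|\le2\eta$, its Lipschitz constant is at most $\min\{2,4\eta/m_{ij}^*\}$. Square, sum over the pairs and use (S).

(b) The isometric images of $\theta^*$ form a closed smooth submanifold of dimension at most $d(d+1)/2$. Its tangent space at $\theta^*$ lies in the kernel of $J$. If $v$ is orthogonal to this space, then $\rho(\theta^*+tv,\theta^*)=t\|v\|+o(t)$ as $t\downarrow0$. Condition (I) and part (a) give
$$
\|Jv\|\ge\bigl(\sqrt{n/A}-\sqrt{32An\eta}\bigr)\|v\|\ge\sqrt{n/(2A)}\,\|v\| .
$$

(c) The vector $\varepsilon^\perp=\varepsilon-\xi$ is orthogonal to the range of $J$, so we must bound $\langle\varepsilon^\perp,Q(v)\rangle$. Let $B=\{i:|v_i|>\eta\}$, so that $|B|\le b:=r^2n^{2/5}$. Write $v=v'+v''$, where $v''$ is the restriction of $v$ to $B$. We treat three terms.

By part (a), (T2) and (T1), with high probability
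$$
\sup_{v'}|\langle\varepsilon^\perp,Q(v')\rangle|\le C\sqrt{n\eta}\,\sqrt n=Cn^{9/10}.
$$

The map $Q$ is $2\sqrt n$-Lipschitz on all of $\mathbb R^{nd}$. Apply (T2) and (T1) for each of the at most $(n+1)^b$ possible sets $B$. A union bound gives
$$
\sup_{v''}|\langle\varepsilon^\perp,Q(v'')\rangle|\le C\sqrt{nb\log n}\le C\omega_n .
$$

Finally, the vector $Q(v)-Q(v')-Q(v'')$ vanishes except on pairs with $i\in B$ and $j\notin B$. There its entries are at most $4|v_j|$ in absolute value. Its $\ell^1$ norm is thus at most $4br\sqrt n\le Cn^{9/10}$. Since $\max_e|\varepsilon_e^\perp|\le C\sqrt{\log n}$ with high probability, the assertion follows. ∎

### 4.5. Proof of Corollary 4.2

Put $v^\circ=J^+\varepsilon$ and $\theta^\circ=\theta^*+v^\circ$. By Lemma 4.5(b), (4.2) and (T1), with high probability
$$
\|\xi\|^2\le2nd,\qquad\|v^\circ\|\le r,\qquad\max_i|v_i^\circ|\le\eta/2,\qquad\langle\xi,K\xi\rangle\le C\log n .
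$$
Then $D(\theta^\circ)-m^*=\xi+Q(v^\circ)$ with $\|Q(v^\circ)\|^2\le Cn^{4/5}$.

For increments $h=D(\theta^*+v)-m^*$ with $\|v\|\le r$, Lemma 4.5(c) allows us to replace $\varepsilon$ by $\xi$ in (4.1) at a cost of $C\omega_n$. The lower bracket at $\theta^\circ$ gives
$$
L(D(\tilde\theta))-L(m^*)\ge L(D(\theta^\circ))-L(m^*)\ge\tfrac12\|\xi\|^2-C\omega_n .
$$
Write $D(\tilde\theta)-m^*=\xi+w$, so that $\|w\|\le C\sqrt n$. The upper bracket gives
$$
L(D(\tilde\theta))-L(m^*)\le\tfrac12\|\xi\|^2-\tfrac12\langle w,(I-K)w\rangle+\langle w,K\xi\rangle+\tfrac12\langle\xi,K\xi\rangle+C\omega_n .
$$
Here $|\langle w,K\xi\rangle|\le\|w\|\langle\xi,K\xi\rangle^{1/2}\le C\sqrt{n\log n}$. The two bounds imply (4.4) and, by (4.2),
$$
\|w-\bar w\mathbf 1\|^2\le C\omega_n .
$$

Now $D(\tilde\theta)-D(\theta^\circ)=w-Q(v^\circ)$. Condition (I) with $c=\bar w$ yields $n\rho^2(\tilde\theta,\theta^\circ)\le C\omega_n$. By (2.1), $\|w-Q(v^\circ)\|^2\le C\omega_n$, and (4.3) follows. ∎

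## 5. Concentration and efficiency

Concavity of $L$ turns the local upper bracket into a global bound. From now on, constants depend only on $A$ and $d$.

**Theorem 5.1.** *Assume (1.2), (B), (S) and (I). There are constants $r$ and $C$ such that, for $n\ge C$, the following holds with probability at least $1-Cn^{-3}$. The maximum in (1.4) is attained, and every maximizer satisfies $\rho(\tilde\theta,\theta^*)\le r$, (4.3) and (4.4).*

*Proof.* Take $r=\max\{2\sqrt{Ad},\ 4AC_0/\kappa\}$. Let $\rho(\theta,\theta^*)\ge r$, and apply an isometry so that $\|\theta-\theta^*\|=\rho(\theta,\theta^*)$. Put $s=r/\|\theta-\theta^*\|$ and $v=s(\theta-\theta^*)$. By homogeneity of $D$,
$$
h=s\{D(\theta)-m^*\}=D(s\theta^*+v)-sD(\theta^*)\in\mathcal H(r).
$$
Condition (I) gives $\|h-\bar h\mathbf 1\|^2\ge nr^2/A$. By (4.1), (4.2) and (4.8),
$$
L(m^*+h)-L(m^*)\le C_0rn-\frac{\kappa r^2n}{2A}+Cn^{4/5}<0 .
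$$
By concavity, the left side is at least $s\{L(D(\theta))-L(m^*)\}$. Thus $\theta$ is worse than $\theta^*$. The remaining configurations form a compact set modulo isometries, so the maximum is attained among them. Corollary 4.2 applies. ∎

To state a risk bound, we truncate the estimated distances on the exceptional event. Define $\hat m_e=\min\{D_e(\tilde\theta),\log n\}$, with $\tilde\theta=0$ if no maximizer exists. Consider the neighborhood
$$
\Theta_0=\{\theta:\ \max_i|\theta_i-\theta_i^*|\le\eta/2\}.
$$

**Theorem 5.2.** *Let $\theta^*$ satisfy (B), (S) and (I), and let $n\ge C$. In the model (1.2),*
$$
\sup_{\theta\in\Theta_0}\mathbb E_\theta\|\hat m-D(\theta)\|^2\le nd+Cn^{19/20}\log n .
$$
*On the other hand, every estimator $m'$ based on the metric data $Z=D(\theta)+\varepsilon$ satisfies*
$$
\sup_{\theta\in\Theta_0}\mathbb E_\theta\|m'-D(\theta)\|^2\ge nd-Cn^{9/10}.
$$

*Proof.* Each $\theta\in\Theta_0$ satisfies (B) and (S) with $4A$ in place of $A$. It also satisfies (I) with radius $\eta/2$, which is all that the preceding proofs use. So Theorem 5.1 holds uniformly over $\Theta_0$.

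On its event, truncation at $\log n$ can only decrease the loss. By (4.3), the loss is at most $(\|\xi\|+C\sqrt{\omega_n})^2$, and $\mathbb E\|\xi\|^2\le nd$. The complementary event contributes at most $Cn^{-3}N\log^2n$. This proves the upper bound.

The lower bound follows by the van Trees argument; see Gill and Levit (1995). Give the $nd$ coordinates of $\theta-\theta^*$ independent priors with density $a^{-1}\cos^2(\pi t/(2a))$ on $[-a,a]$, where $a=\eta/(2\sqrt d)$. This prior is supported in $\Theta_0$, and each coordinate has Fisher information $\pi^2/a^2$.

Let $J(\theta)$ be the derivative of $D$, which exists almost everywhere. Let $\mathsf s$ be the gradient in $\theta$ of the logarithm of the joint density of $(\theta,Z)$. Integration by parts gives
$$
\mathbb E\bigl\langle m'-D(\theta),\,(J^+)^\top\mathsf s\bigr\rangle=\mathbb E\operatorname{tr}\{J(\theta)J^+\}.
$$
With $\|\cdot\|_F$ denoting the Frobenius norm, we also have
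$$
\mathbb E\|(J^+)^\top\mathsf s\|^2=\mathbb E\|J(\theta)J^+\|_F^2+\pi^2a^{-2}\|J^+\|_F^2 .
$$
Lemma 4.5 gives $\|J(\theta)-J\|_{\rm op}\le Cn^{2/5}$ and $\|J^+\|_F\le C$. So $J(\theta)J^+-P$ has rank at most $p$ and Frobenius norm at most $Cn^{2/5}$. The first expectation is therefore at least $p-Cn^{9/10}$, and the second is at most $p+Cn^{9/10}$. By the Cauchy–Schwarz inequality, the Bayes risk is at least $p-Cn^{9/10}$. Lemma 4.5(b) completes the proof. ∎

**Remark 5.1.** The efficiency statement uses the Gaussian errors in (1.2) and concerns the global maximizer in (1.4). The inner problem (1.3) is concave, but the optimization over configurations is nonconvex, as it is for Kruskal's stress. We make no claim about its computational cost. The exponents in the remainders have not been optimized.

## 6. Example: an i.i.d. configuration

We check the conditions of Section 2.2 under (X), so that the two criteria can be compared in the same model. Constants in this section depend on $\mu$ and $\sigma$.

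**Proposition 6.1.** *Assume (X) and put $\theta^*=x/\sigma$. There is a constant $A$ such that (B), (S) and (I) hold with probability at least $1-C\exp(-cn^{4/5})$.*

*Proof.* Condition (B) is immediate. The first coordinate of $\theta_j^*$ has a bounded density. Given $\theta_i^*$, each term in (S) therefore has expectation at most $C\eta$, and (S) follows from the Chernoff bound. The proof of (I) has three steps.

*Step 1: nondegenerate tuples.* Let $q=2d+6$ and fix a small $c_0>0$. Call a tuple of distinct objects $(i_1,\dots,i_q,j_1,\dots,j_q)$ *good* if the $q\times q$ matrix $(|\theta^*_{i_a}-\theta^*_{j_b}|)$ has smallest singular value at least $2c_0$. Call a tuple $(i_0,\dots,i_d)$ *good* if the same holds for the matrix with columns $\theta^*_{i_a}-\theta^*_{i_0}$, $a=1,\dots,d$.

The distance matrix of two or more distinct points in a Euclidean space is nonsingular (Schoenberg, 1937). Placing both halves of a $2q$-tuple near $q$ distinct points of the support shows that good $2q$-tuples have positive probability for small $c_0$. The same is true of $(d+1)$-tuples, because $\mu$ has a density.

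Decrease $c_0$ if necessary. By Hoeffding's inequality for $U$-statistics, good tuples of each kind make up a fraction at least $c_0$ of all tuples, with probability at least $1-2e^{-cn}$. For large $n$, their singular values remain at least $c_0$ in every configuration $\theta^\circ$ allowed in (I). The remaining steps are deterministic.

*Step 2: the additive constant.* Fix $\theta^\circ$, $\theta$ and the shift $c$ in (I). Put
$$
z=D(\theta)-D(\theta^\circ)-c\mathbf 1,\qquad s=\|z\|/\sqrt N .
$$
We claim that $|c|\le Cs$. By Markov's inequality, there is a good $2q$-tuple on whose pairs $|z_e|\le Cs$. On the corresponding $q\times q$ array, entry by entry,
$$
D_e^2(\theta)-D_e^2(\theta^\circ)-c^2=2cD_e(\theta^\circ)+z_e\{2D_e(\theta^\circ)+2c+z_e\}.
$$
A matrix of squared distances in $\mathbb R^d$ has rank at most $d+2$. The left side thus has rank at most $2d+5<q$, and therefore
$$
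2c_0|c|\le Cs\,(1+|c|+s).
$$
This proves the claim when $s\le s_0$, for a small constant $s_0>0$.

If $s>s_0$, choose $d+2$ objects on whose pairs $|z_e|\le Cs$. Their distances in $\theta$ lie in $[c-b,c+b]$ with $b=C(1+s)$. In particular, $c\ge-b$. There are no $d+2$ distinct equidistant points in $\mathbb R^d$. By compactness, the largest distance among any $d+2$ points is at least $\beta$ times the smallest, for some $\beta=\beta(d)>1$. Hence $c+b\ge\beta(c-b)$, and again $|c|\le Cs$.

It therefore suffices to prove (I) with $c=0$. We keep the notation $z$ and $s$ for this case.

*Step 3: trilateration.* By Markov's inequality, there is a good tuple of anchors $i_0,\dots,i_d$ such that $|z_e|\le Cs$ on pairs of anchors and
$$
\sum_jb_j^2\le Cns^2,\qquad b_j=s+\sum_{a=0}^d|z_{i_aj}|,
$$
where $z_{jj}=0$.

We first apply an isometry to $\theta$ so that $|\theta_{i_a}-\theta^\circ_{i_a}|\le Cs$ for all anchors. Translate $\theta_{i_0}$ to $\theta^\circ_{i_0}$. If $s\ge1$, this is enough. Otherwise, the Gram matrices of the edges from $i_0$ in the two configurations differ by at most $Cs$. One of them has eigenvalues at least $c_0^2$, so their square roots also differ by at most $Cs$. The polar decomposition supplies the required orthogonal map.

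Now, for every $j$ and $a$,
$$
\bigl|\,|\theta_j-\theta^\circ_{i_a}|-|\theta^\circ_j-\theta^\circ_{i_a}|\,\bigr|\le Cb_j .
$$
If $b_j\ge1$, boundedness of the distances in $\theta^\circ$ gives $|\theta_j-\theta_j^\circ|\le Cb_j$. If $b_j<1$, the squares of these two distances also differ by at most $Cb_j$. Subtracting the relation for $a=0$ gives
$$
|\langle\theta_j-\theta_j^\circ,\ \theta^\circ_{i_a}-\theta^\circ_{i_0}\rangle|\le Cb_j,\qquad a=1,\dots,d .
$$
Since the anchors are good, we again obtain $|\theta_j-\theta_j^\circ|\le Cb_j$. Summing over $j$ yields $n\rho^2(\theta,\theta^\circ)\le Cn^2s^2\le C\|z\|^2$. ∎

**Corollary 6.2.** *Assume (X) and (1.2). For every $\sigma>0$, almost surely for all large $n$, the estimator (1.4) exists, satisfies (4.3) and (4.4), and has loss $\ell(\tilde\theta,x)\le C/n$. For $\sigma\notin\Sigma_\mu$, the loss of every local minimizer of Kruskal's stress stays above a positive constant.*

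*Proof.* Apply Proposition 6.1, Theorem 5.1 conditionally on the points, and the Borel–Cantelli lemma. Note that $\ell(\tilde\theta,x)\le\sigma^2\rho^2(\tilde\theta,\theta^*)/n$. The last assertion is Theorem 3.1(b). ∎
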